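\documentclass{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\hil}{\mathcal{H}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\Cp}{C^*_{\ell_p}}
\newcommand{\Cq}{C^*_{\ell_q}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Abstract non-isomorphism of $\ell_p$ group $C^*$-algebras]{Abstract non-isomorphism of hyperbolic group $C^*$-algebras associated with $\ell_p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 46L05; Secondary 22D25, 20F67}


\keywords{$C^*$-algebras, free groups, hyperbolic groups, positive definite functions}

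\begin{abstract}
Let $\Gamma$ be a non-elementary hyperbolic group and let $2\leq p,q\leq\infty$. We prove that there is a unital $*$-homomorphism from $\Cq(\F_2)$ to $\Cp(\Gamma)$ if and only if $q\geq p$. It follows that the algebras $\Cp(\Gamma)$ are pairwise non-isomorphic as abstract $C^*$-algebras, and even pairwise Morita inequivalent. This strengthens Okayasu's theorem that the canonical quotient maps between them are not injective, and it completes the classification of the algebras $\Cp(\F_d)$.
\end{abstract}

\maketitle

\section{Introduction}

To a countable discrete group $\Gamma$ and an exponent $p\in[2,\infty]$, Brown and Guentner \cite{bg} attach a completion $\Cp(\Gamma)$ of the group ring. It is the reduced group $C^*$-algebra for $p=2$ and the full one for $p=\infty$. Okayasu \cite{ok} determines the positive definite functions on the free group $\F_d$ which extend to $\Cp(\F_d)$. His principal conclusion is that the canonical quotient map from $\Cp(\F_d)$ onto $\Cq(\F_d)$ is not injective for $q<p$, a fact found independently by Higson and by Ozawa. Wiersma \cite{wi} carries this conclusion over to all groups containing $\F_2$. Samei and Wiersma \cite{sw} extend the characterization itself to groups with rapid decay and a strong form of the Haagerup property.

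These results compare norms on the group ring. They do not exclude an isomorphism which moves the group elements. The familiar invariants do not help in the range $2<p<\infty$: the algebras $\Cp(\F_d)$ all have a unique trace \cite{ok}, are all $KK$-equivalent \cite{bew}, and all fail exactness and the local lifting property \cite{rw}. To our knowledge, no two of them were known to be abstractly non-isomorphic.

In this paper, we show that $p$ can be recovered from the $C^*$-algebra alone. Let $\Gamma$ be a subgroup of a hyperbolic group, and assume that it contains $\F_2$. For instance, $\Gamma$ may be a non-abelian free group or an infinite hyperbolic group with Property (T). Our main result (Theorem \ref{main}) says that
$$\mbox{there is a unital $*$-homomorphism } \Cq(\F_d)\to\Cp(\Gamma)\iff q\geq p.$$
Therefore the algebras $\Cp(\Gamma)$, $p\in[2,\infty]$, are pairwise non-isomorphic, and the same proof excludes Morita equivalence. For free groups, we obtain that $\Cp(\F_d)\cong\Cq(\F_{d'})$ only if $(p,d)=(q,d')$, and that every $*$-homomorphism from $\Cq(\F_{d'})$ to $\Cp(\F_d)$ is zero when $q<p$.

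Okayasu's estimate bounds a sum of $n$ free elements in $\Cq(\F_2)$, with unitary coefficients, by $2n^{1-1/q}$. We prove the opposite bound $n^{1-1/p-\eta}$ for suitable free families in an \emph{arbitrary} trace preserving copy of $\F_2$ inside $\Cp(\Gamma)$. This requires matrix valued positive definite functions in $\ell_p$ which are adapted to that copy. We construct them by a ping-pong version of the method of Pytlik and Szwarc \cite{ps}.

\section{Preliminaries}\label{pre}

We keep the notation of \cite{ok}. The norm of $\ell_p(\Gamma)$ is written $|\cdot|_p$, the left regular representation is $\lambda$, and $f^*(s)=\overline{f(s^{-1})}$. Inner products are linear in the first variable. We write $\tr$ for the normalized trace on matrices and $\K$ for the compact operators on $\ell_2$.

A unitary representation is an $\ell_p$-representation if its coefficients with respect to some dense subspace lie in $\ell_p(\Gamma)$. The algebra $\Cp(\Gamma)$ is the completion of $\C\Gamma$ for the supremum $\|\cdot\|_{\ell_p}$ of the norms in these representations. We denote by $\tau$ the canonical trace on $C^*_\lambda(\Gamma)$ and on $\Cp(\Gamma)$, and also its normalized extension to matrices over them. For $T$ in either algebra, put $\hat T(s)=\tau(s^{-1}T)$. Then $|\hat T|_2\leq\|T\|$.

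The class of $\ell_p$-representations is stable under direct sums, restriction to subgroups, and tensor products with arbitrary unitary representations. In particular, an inclusion $\Lambda\subset\Gamma$ induces a unital trace preserving $*$-homomorphism $\Cp(\Lambda)\to\Cp(\Gamma)$. Suppose that $\Phi\colon\Gamma\to M_N$ is positive definite, $\Phi(e)=1$, and the entries of $\Phi$ lie in $\ell_p(\Gamma)$. Then the minimal dilation of $\Phi$ is an $\ell_p$-representation, so $\Phi$ extends to a unital completely positive map on $\Cp(\Gamma)$.

For elements $T_1,\dots,T_n$ of a $C^*$-algebra, we set
$$\Theta(T_1,\dots,T_n)=\sup\left\{\Big\|\sum_{i=1}^nV_i\otimes T_i\Big\| : N\geq1,\ V_1,\dots,V_n\in M_N\ \mbox{unitary}\right\}.$$
This quantity does not increase under complete contractions. It is the norm version of the joint numerical radius of \cite{fkp}, which Paulsen, Rahaman and Samei \cite{prs} have recently applied to the canonical generators of $\Cp(\F_d)$.

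If $\Gamma$ has a fixed finite symmetric generating set, then $|s|$ is the word length, and $W_k$ and $B_k$ are the sphere and the ball of radius $k$. The Gromov product is $(x|y)=\frac12(|x|+|y|-|x^{-1}y|)$. The group is hyperbolic if there is an integer $\delta\geq0$ such that
\begin{equation}\label{hyp}
(x|z)\geq\min\{(x|y),(y|z)\}-\delta\ \ \ \mbox{for all}\ x,y,z\in\Gamma.
\end{equation}
We call $w_1,\dots,w_n\in\F_2$ free if they freely generate a subgroup of rank $n$.

The following results will be used. Here $2\leq d<\infty$, and numbers in \cite{ok} refer to its arXiv version.

\begin{itemize}
\item[(P1)] If $2\leq q<\infty$, $1/q+1/q'=1$ and $f$ is supported in $W_k\subset\F_d$, then $\|f\|_{\ell_q}\leq(k+1)|f|_{q'}$ \cite[Lemma 3.3 and the proof of Theorem 3.4]{ok}. The case $q=2$ is Haagerup's inequality \cite{ha}.
\item[(P2)] For $2\leq q<\infty$, the only tracial state on $\Cq(\F_d)$ is $\tau$ \cite[Corollary 3.9]{ok}.
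\item[(P3)] If $\nu$ is the uniform probability measure on $W_1\subset\F_2$, then $\|\lambda(\nu)\|=\sqrt3/2$ \cite{ke}.
\item[(P4)] If $\Gamma$ is hyperbolic, there is $\kappa\geq1$ such that $\|\lambda(f)\|\leq\kappa R^\kappa|f|_2$ whenever $R\geq1$ and $f$ is supported in $B_R$ \cite{jo,dlh}.
\item[(P5)] For every $p$, the quotient map $\Cp(\F_d)\to C^*_\lambda(\F_d)$ is a $KK$-equivalence \cite{bew}, and $K_1(C^*_\lambda(\F_d))=\mathbb{Z}^d$ \cite{pv}.
\end{itemize}

We also need Bernstein's estimate: a polynomial $F$ of degree at most $D$ with $|F|\leq1$ on $[-1,1]$ satisfies
\begin{equation}\label{bern}
|F(z)|\leq\exp(D|z|)\ \ \ \mbox{for}\ z\in\C.
\end{equation}
Indeed, write $z=(\zeta+\zeta^{-1})/2$ with $|\zeta|\geq1$. The maximum principle gives $|F(z)|\leq|\zeta|^D$, and $\log|\zeta|\leq\sinh\log|\zeta|\leq|z|$.

\section{Positive definite functions on a hyperbolic group}

We begin with the upper bound, which comes directly from \cite{ok}.

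\begin{lemma}\label{upper}
Let $2\leq q<\infty$ and $n\geq2$. If $w_1,\dots,w_n\in\F_2$ are free, then $\Theta(w_1,\dots,w_n)\leq2n^{1-1/q}$ in $\Cq(\F_2)$.
\end{lemma}

\begin{proof}
Let $\pi$ be a faithful $\ell_q$-representation of $\Cq(\F_2)$. The unitaries $V_i\otimes\pi(w_i)$ define an $\ell_q$-representation of $\F_n$. Apply (P1) to the sum of its generators.
\end{proof}

The next lemma is our source of positive definite functions. It is modelled on \cite{ps}, where $P$ is the operator on $\ell_2(\F_n)$ which deletes the last letter of a word. In that case, the factorization in the proof is a form of the Ihara--Bass identity \cite{ba}.

Let $\pi$ be a unitary representation of a group $\Gamma$ on $\hil$. Suppose that for each $j\in\{\pm1,\dots,\pm n\}$ we are given an isometry $J_j\colon\ell_2(\Gamma)\to\hil$ intertwining $\lambda$ and $\pi$, a set $A_j\subset\Gamma$, and a unitary $V_j\in M_N$, where
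$$A_{-j}=\Gamma\setminus A_j\ \ \ \mbox{and}\ \ \ V_{-j}=V_j^*.$$
Let $\chi_j$ be the projection of $\ell_2(\Gamma)$ onto $\ell_2(A_j)$, and put
$$Q_j=J_j\chi_jJ_j^*,\qquad P_j=J_{-j}\chi_jJ_j^*,\qquad Q=\sum_j1\otimes Q_j,\qquad P=\sum_jV_j\otimes P_j.$$
We write $\pi(s)$ also for $1\otimes\pi(s)$ on $\C^N\otimes\hil$.

\begin{lemma}\label{posdef}
Assume that the projections $Q_j$ are mutually orthogonal. Let $E\subset\hil$ be a finite dimensional subspace on which they all vanish, and let $\iota$ be the inclusion of $\C^N\otimes E$ in $\C^N\otimes\hil$. Assume also that for each $s\in\Gamma$ we have $P^m\pi(s)\iota=0$ for large $m$. Then $\|P\|^2\leq2n$, and for every $\alpha\in[-1,1]$ the function
$$\Phi^\alpha(s)=\sum_{m=0}^\infty\alpha^m\Phi_m(s),\ \ \ \mbox{where}\ \Phi_m(s)=\iota^*P^m\pi(s)\iota,$$
is positive definite with $\Phi^\alpha(e)=1$.
\end{lemma}

\begin{proof}
Orthogonality means that $\chi_iJ_i^*J_j\chi_j=0$ for $i\neq j$. Together with $\chi_j+\chi_{-j}=1$, this gives
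$$PQ=P,\qquad PP^*+Q=\sum_j1\otimes J_jJ_j^*,\qquad P+P^*=\sum_jV_j\otimes J_{-j}J_j^*.$$
Hence $\|P\|^2\leq2n$ and $P\iota=0$, so $\Phi^\alpha(e)=1$. Moreover $PP^*+Q$ and $P+P^*$ commute with $\pi$.

Put $D_\alpha=1-\alpha^2Q$. For real $\alpha$ with $|\alpha|<(2n)^{-1/2}$, we have $D_\alpha^{-1}=1+\alpha^2(1-\alpha^2)^{-1}Q$, and so
$$\Omega_\alpha:=(1-\alpha P)D_\alpha^{-1}(1-\alpha P^*)=1+\frac{\alpha^2(PP^*+Q)-\alpha(P+P^*)}{1-\alpha^2}.$$
Thus $\Omega_\alpha^{-1}=R_\alpha^*D_\alpha R_\alpha$ commutes with $\pi$, where $R_\alpha=\sum_m\alpha^mP^m$. For $v,v'\in\C^N\otimes E$, we have $D_\alpha R_\alpha v'=v'$, and therefore
\begin{equation}\label{gram}
\langle D_\alpha R_\alpha\pi(s)v,R_\alpha\pi(t)v'\rangle=\langle\Omega_\alpha^{-1}\pi(t^{-1}s)v,v'\rangle=\langle\Phi^\alpha(t^{-1}s)v,v'\rangle.
\end{equation}
The sums defining $R_\alpha\pi(s)v$ and $R_\alpha\pi(t)v'$ are finite. Hence the first and last terms of \eqref{gram} are polynomials in $\alpha$, and they agree for all real $\alpha$. Since $D_\alpha\geq0$ for $|\alpha|\leq1$, the lemma follows.
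\end{proof}

The following two lemmas produce the isometries $J_j$ and the sets $A_j$. We say that $f_1,\dots,f_n\in\ell_2(\Gamma)$ form a Bessel family if $|\sum_iz_if_i|_2\leq|z|_2$ for all $z\in\C^n$.

\begin{lemma}\label{wander}
Let $f_1,\dots,f_n\in c_c(\Gamma)$ be a Bessel family with $\|\lambda(f_i)\|\leq M$. Let $F\subset\Gamma$ be a finite symmetric set containing $e$, and put $c=(M^2+2|F|)^{-1/2}$. Then there is a unitary representation $\pi$ with vectors $\xi,\eta_1,\dots,\eta_n$ such that
$$\langle\pi(s)\xi,\xi\rangle=\langle\pi(s)\eta_i,\eta_i\rangle=\delta_e(s),\qquad\langle\pi(s)\xi,\eta_i\rangle=c\,\overline{f_i(s)},$$
and, for $i\neq j$,
$$\langle\pi(s)\eta_i,\eta_j\rangle=\begin{cases}c^2\langle\lambda(s)f_i,f_j\rangle&\mbox{if}\ s\notin F,\\ 0&\mbox{if}\ s\in F.\end{cases}$$
\end{lemma}

\begin{proof}
Put $\theta_{ij}(s)=\langle\lambda(s)f_i,f_j\rangle$. Define $\psi_{ii}=\delta_e-c^2\theta_{ii}$, and for $i\neq j$ let $\psi_{ij}$ be $-c^2\theta_{ij}$ on $F$ and $0$ elsewhere. The Hermitian kernel $\psi_{ij}(t^{-1}s)$ on $\Gamma\times\{1,\dots,n\}$ defines an operator $1-c^2K_1-c^2K_2$, where $K_1$ comes from $i=j$ and $K_2$ from $i\neq j$.

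Right convolution by $f_i$ has norm $\|\lambda(f_i)\|$, so $\|K_1\|\leq M^2$. Each matrix $(\theta_{ij}(s))_{i,j}$ is a contraction by the Bessel property, so its off-diagonal part has norm at most $2$. Hence $\|K_2\|\leq2|F|$.

The kernel is therefore positive, and it is left invariant. It yields a unitary representation $\pi'$ with vectors $\zeta_i$ such that $\langle\pi'(s)\zeta_i,\zeta_j\rangle=\psi_{ij}(s)$. Take $\pi=\lambda\oplus\pi'$, $\xi=\delta_e\oplus0$ and $\eta_i=cf_i\oplus\zeta_i$.
\end{proof}

From here through Lemma \ref{family}, $\Gamma$ is a hyperbolic group.

\begin{lemma}\label{half}
Let $k\geq0$ and $r,r'>k+\delta$. Let $X_+\subset W_r$ and $X_-\subset W_{r'}$ satisfy $(x|x')\leq k$ for all $x\in X_+$ and $x'\in X_-$. Then there is a partition $\Gamma=A_+\sqcup A_-$ such that, for each sign,
\begin{enumerate}
\item $A_\pm\cap X_\pm^{-1}=\emptyset$;
\item $|yz|>|y|$ whenever $y\in A_\pm$, $z\in X_\pm X_\pm^{-1}$ and $|z|>2k+4\delta$.
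\end{enumerate}
\end{lemma}

\begin{proof}
Let $A_+$ be the set of all $y$ with $(y^{-1}|x)\leq k+\delta$ for every $x\in X_+$. If $y\notin A_+$, then $(y^{-1}|x)>k+\delta$ for some $x\in X_+$, and \eqref{hyp} forces $(y^{-1}|x')\leq k+\delta$ for every $x'\in X_-$. So for each sign,
$$(y^{-1}|x)\leq k+\delta\ \ \ \mbox{for}\ y\in A_\pm,\ x\in X_\pm.$$
Since $(x|x)=|x|>k+\delta$, we get (1).

For (2), write $z=x_1x_2^{-1}$ with $x_1,x_2\in X_\pm$. As $|x_1|=|x_2|$, we have $(z|x_1)=|z|/2>k+2\delta$. By \eqref{hyp}, $(y^{-1}|z)\leq k+2\delta<|z|/2$. Hence $|yz|=|y|+|z|-2(y^{-1}|z)>|y|$.
\end{proof}

Let $k\geq0$ and $R\geq1$ be integers. We call $(a_i,b_i)_{i=1}^n$ a $(k,R)$-family if $(a_i)$ and $(b_i)$ are Bessel families, and there are $r,r'\leq R$, $X\subset W_r$ and $Y\subset W_{r'}$ such that
$$\mathrm{supp}(a_i)\subset Y,\qquad\mathrm{supp}(b_i)\subset X,\qquad(y^{-1}|x)\leq k\ \ \mbox{for}\ y\in Y,\ x\in X.$$
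The last condition bounds the cancellation in the products $a_i*b_i$. Combining the last three lemmas, we obtain a lower bound for $\Theta$ in which the loss is only polynomial in $R$.

\begin{lemma}\label{lower}
There is a constant $C\geq1$, depending only on $\Gamma$, with the following property. For every $p\in[2,\infty]$, every $(k,R)$-family $(a_i,b_i)_{i=1}^n$ and all $T_1,\dots,T_n\in\Cp(\Gamma)$,
$$\Big|\sum_{i=1}^n\langle\hat T_i,a_i*b_i\rangle\Big|\leq C^{k+1}R^C\,n^{1/p}\,\Theta(T_1,\dots,T_n).$$
\end{lemma}

\begin{proof}
By continuity, we may assume that all $T_i$ lie in $\C\Gamma$ and are supported in a ball $B_L$. Put $M=\kappa R^\kappa$, with $\kappa$ as in (P4).

Suppose first that $r\leq k+\delta$. The Bessel property gives $\sum_i|b_i(s)|^2\leq1$ for each $s$, so $\sum_i|a_i*b_i|_2^2\leq M^2|B_{k+\delta}|$. Averaging over signs $V_i=\pm1$ shows that $\sum_i|\hat T_i|_2^2\leq\Theta(T_1,\dots,T_n)^2$. The Cauchy--Schwarz inequality then gives the assertion. The case $r'\leq k+\delta$ is symmetric. So we assume $r,r'>k+\delta$.

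\emph{Construction.} Apply Lemma \ref{half} to $X_+=X$ and $X_-=Y^{-1}$. Apply Lemma \ref{wander}, with $F=B_{2k+4\delta}$, to $(b_i)$ and to $(a_i^*)$. This gives $(\pi_+,\xi_+,\eta_1,\dots,\eta_n)$ and $(\pi_-,\xi_-,\eta_{-1},\dots,\eta_{-n})$, with the same constant $c$. Put
$$\pi=\pi_+\oplus\pi_-,\qquad J_j\delta_y=\pi(y)\eta_j,\qquad E=\C\xi_+\oplus\C\xi_-.$$
Let $A_j$ be $A_+$ or $A_-$ according to the sign of $j$. The unitaries $V_j$ are arbitrary for the moment.

Suppose that $i\neq j$, $y'\in A_j$ and $\langle J_i\delta_y,J_j\delta_{y'}\rangle\neq0$. Then $i$ and $j$ have the same sign, and $y'^{-1}y\in X_\pm X_\pm^{-1}\setminus F$ for that sign. By Lemma \ref{half} (2),
\begin{equation}\label{descent}
|y'|<|y|\leq|y'|+2R.
\end{equation}
If also $y\in A_i$, then $|y|<|y'|$ by symmetry, which is impossible. Hence the $Q_j$ are mutually orthogonal. They vanish on $E$ by Lemma \ref{half} (1).

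Note that $P_{-j}P_j=0$. Let $v\in E$ and $m\geq1$. Then $P_{j_m}\cdots P_{j_1}\pi(s)v$ vanishes unless $j_{l+1}\neq-j_l$ for all $l$. In that case, by \eqref{descent}, it is a linear combination of vectors $J_{-j_m}\delta_{y_m}$, where $y_m$ is the last term of a sequence with
$$\big||y_1|-|s|\big|\leq R,\qquad|y_{l+1}|<|y_l|\leq|y_{l+1}|+2R.$$
Such a vector is orthogonal to $E$ if $|y_m|>R$. It follows that
\begin{gather}
P_{j_m}\cdots P_{j_1}\pi(s)E=0\ \ \ \mbox{if}\ m>|s|+R+1,\label{nil}\\
\Phi_m(s)=0\ \ \ \mbox{if}\ |s|>2Rm.\label{supp}
\end{gather}
In particular, Lemma \ref{posdef} applies.

\emph{Summability.} Fix unit vectors $v,v'\in\C^N\otimes E$ and $m\geq1$, and put $\varphi_m(s)=\langle\Phi_m(s)v,v'\rangle$. The vectors $\pi(s)v$ are orthonormal, so
$$|\varphi_m|_2\leq\|P^{*m}v'\|\leq(2n)^{m/2}.$$
Suppose that $\varphi_m(s)\neq0$. By \eqref{nil} and \eqref{supp}, the polynomial $\alpha\mapsto\langle\Phi^\alpha(s)v,v'\rangle$ has degree at most $2Rm+R+1\leq4Rm$. By Lemma \ref{posdef}, it is bounded by $1$ on $[-1,1]$. Now \eqref{bern} and Cauchy's estimate on the circle of radius $1/(4R)$ give
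$$|\varphi_m|_\infty\leq(4R)^m\exp(m)\leq(11R)^m.$$
Hence $|\varphi_m|_p\leq|\varphi_m|_\infty^{1-2/p}|\varphi_m|_2^{2/p}\leq(11R(2n)^{1/p})^m$. We choose
$$\alpha=(12R)^{-1}(2n)^{-1/p}.$$
Then the entries of $\Phi^\alpha$ lie in $\ell_p(\Gamma)$. Consequently its corner
$$\Psi(s)=\sum_{m\geq1}\alpha^m\sum_{j_1,\dots,j_m}\langle P_{j_m}\cdots P_{j_1}\pi(s)\xi_+,\xi_-\rangle\,V_{j_m}\cdots V_{j_1}$$
extends to a complete contraction $\Psi\colon\Cp(\Gamma)\to M_N$.

\emph{Choice of the unitaries.} By residual finiteness, $\F_n$ has a finite quotient in which every non-trivial word of length at most $L+R+2$ survives. Let $V_1,\dots,V_n$ be the images of the generators in the regular representation of this quotient. For $|s|\leq L$, only reduced words of length at most $L+R+1$ occur in $\Psi(s)$. So for $1\leq i\leq n$,
\begin{align*}
\tr(V_i^*\Psi(s))&=\alpha\langle P_i\pi(s)\xi_+,\xi_-\rangle\\
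&=\alpha\sum_{y\in A_+}\langle\pi(s)\xi_+,\pi(y)\eta_i\rangle\langle\pi(y)\eta_{-i},\xi_-\rangle\\
&=\alpha c^2\sum_{y\in A_+}\overline{b_i(y^{-1}s)}\;\overline{a_i(y)}=\alpha c^2\,\overline{(a_i*b_i)(s)}.
\end{align*}
The last equality holds because $Y\subset A_+$, by Lemma \ref{half} (1). Evaluating $\sum_i\overline{V_i}\otimes\Psi(T_i)$ at the unit vector $N^{-1/2}\sum_le_l\otimes e_l$, we get
$$\alpha c^2\Big|\sum_i\langle\hat T_i,a_i*b_i\rangle\Big|=\Big|\sum_i\tr(V_i^*\Psi(T_i))\Big|\leq\Theta(T_1,\dots,T_n).$$
Since $(\alpha c^2)^{-1}=12R(2n)^{1/p}(\kappa^2R^{2\kappa}+2|B_{2k+4\delta}|)$, the proof is complete.
\end{proof}

It remains to find $(k,R)$-families which correlate with a given copy of $\F_2$. To control cancellation, we use the sets
$$X(g,\sigma)=\{x\in\Gamma:(x^{-1}|g)=\sigma\},$$
where $g\in\Gamma$ and $\sigma\in\frac12\mathbb{Z}\cap[0,|g|]$. For fixed $g$, they partition $\Gamma$.

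\begin{lemma}\label{cancel}
Let $x,x'\in\Gamma$, let $l\geq0$ be an integer, and let $G$ be the set of all $g\in W_l$ with $x\in X(g,\sigma)$ and $x'\in X(g^{-1},\sigma')$.
\begin{enumerate}
\item If $\sigma+\sigma'<l-\delta$, then $(x^{-1}|gx'^{-1})\leq l$ for every $g\in G$.
\item If $\sigma+\sigma'\geq l-\delta$, then $|G|\leq|B_{14\delta+2}|$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $(gx'^{-1}|g)=l-\sigma'>\sigma+\delta$ and $(x^{-1}|g)=\sigma$. By \eqref{hyp}, $(x^{-1}|gx'^{-1})\leq\sigma+\delta\leq l$.

(2) Let $g,h\in G$. By \eqref{hyp}, $(g|h)\geq\sigma-\delta$ and $(g^{-1}|h^{-1})\geq\sigma'-\delta$. Put $t=\lfloor\sigma\rfloor$, so that $l-t\leq\sigma'+\delta+1$. Cut geodesic words to write $g=g_1g_2$ and $h=h_1h_2$ with $|g_1|=|h_1|=t$. Using \eqref{hyp} twice for each estimate, we get
$$(g_1|h_1)\geq t-3\delta,\qquad(g_2^{-1}|h_2^{-1})\geq l-t-4\delta-1.$$
Thus $|g_1^{-1}h_1|\leq6\delta$ and $|h_2g_2^{-1}|\leq8\delta+2$. Hence $h\in g_1B_{14\delta+2}\,g_2$.
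\end{proof}

A map $h\mapsto u_h$ from $\F_2$ to $M_m(C^*_\lambda(\Gamma))$ or to $M_m(\Cp(\Gamma))$ will be called a \emph{regular copy} of $\F_2$ if
$$u_{gh}=u_gu_h,\qquad u_{h^{-1}}=u_h^*,\qquad\tau(u_e)>0,\qquad\tau(u_h)=0\ \ \mbox{for}\ h\neq e.$$
We assume nothing about the decay of the Fourier coefficients of $u_h$. In the next lemma, the essential point is that $C_1$ does not depend on $K$.

\begin{lemma}\label{family}
Let $u$ be a regular copy of $\F_2$ in $M_m(C^*_\lambda(\Gamma))$. There is $C_1>1$ such that, for every integer $K$ with $2^K>C_1$, the following holds with some $D=D(K)$. For all sufficiently large integers $\ell$, and with $n=\lfloor(6/5)^{K\ell}\rfloor$, there are free elements $w_1,\dots,w_n\in\F_2$, indices $\beta,\beta'$, and a $(k,R)$-family $(a_i,b_i)_{i=1}^n$ such that $k\leq C_1\ell$, $R\leq D\ell$ and
$$\Big|\sum_{i=1}^n\langle\hat T_i,a_i*b_i\rangle\Big|\geq C_1^{-\ell}n,\ \ \ \mbox{where}\ T_i=(u_{w_i})_{\beta\beta'}.$$
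\end{lemma}

\begin{proof}
Let $L^2$ be the completion of $M_m(C^*_\lambda(\Gamma))$ for the norm $\|x\|_2=\tau(x^*x)^{1/2}$. The traces $\tau$ and $\tau\otimes\bar\tau$ are faithful, the latter on the minimal tensor product with the conjugate algebra. Hence for $f\in c_c(\F_2)$,
\begin{equation}\label{isom}
\Big\|\sum_hf(h)u_h\Big\|=\Big\|\sum_hf(h)u_h\otimes\overline{u_h}\Big\|=\|\lambda(f)\|.
\end{equation}
We regard $U\in M_m(\C\Gamma)$ as a function from $\Gamma$ to $M_m$, and write $U^X$ for its restriction to $X\subset\Gamma$. Each entry of $U$ has $\ell_2$-norm at most $\min\{\|U\|,\sqrt m\|U\|_2\}$.

Let $S$ consist of the two generators of $\F_2$ and their inverses. An $\varepsilon$-approximation is a family $(U_t)_{t\in S}$ in $M_m(\C\Gamma)$ with
$$\|U_t\|\leq1,\qquad U_{t^{-1}}=U_t^*,\qquad\|U_t-u_t\|\leq\varepsilon.$$
First fix a $0.01$-approximation $(U'_t)$, supported in $B_{D_1}$ for an integer $D_1\geq1$, and put
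$$C_0=2|B_1|^{2D_1},\qquad C_1=2C_0.$$
Given $K$, choose $\varepsilon\leq0.01$ with $(1-\varepsilon)^{40K}\geq0.9$. Then choose an $\varepsilon$-approximation $(U_t)$, supported in some ball $B_{D_2}$. Put
$$L=20K\ell,\qquad k=2D_1\ell,\qquad R=D_2L+k.$$
Then $k\leq C_1\ell$, and $R=D\ell$ with $D=20KD_2+2D_1$.

For a sequence $\omega=(t_1,\dots,t_j)$ in $S$, let $u_\omega$, $U_\omega$ and $U'_\omega$ be the corresponding ordered products. Let $\omega,\omega'\in S^L$ and $\gamma\in S^{2\ell}$ be independent and uniformly distributed. Let $w\in\F_2$ be the element represented by $\omega\gamma\omega'^{-1}$. We study the expectation
$$\cI=\E\,\tau(u_w^*\,U_\omega U'_\gamma U_{\omega'}^*).$$

\emph{Step 1: a lower bound for $\cI$.} Define self-adjoint contractions on $L^2$ by
$$\cL x=\frac14\sum_{t\in S}u_t^*xU_t,\qquad\cL'x=\frac14\sum_{t\in S}u_t^*xU'_t.$$
Then $\|\cL-\cL'\|\leq0.02$ and $\|\cL u_e-u_e\|_2\leq\varepsilon\|u_e\|_2$. Put $y=\cL^Lu_e=\E(u_\omega^*U_\omega)$. For a self-adjoint operator $H$ and a vector $v$, the sequence $\|H^jv\|$ is logarithmically convex. Therefore
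$$\|y\|_2\geq(1-\varepsilon)^L\|u_e\|_2,\qquad\|\cL y\|_2\geq(1-\varepsilon)\|y\|_2.$$
So $\|\cL'y\|_2\geq0.97\|y\|_2$. By the trace property and logarithmic convexity again,
\begin{equation}\label{total}
\cI=\E\,\tau(u_\gamma^*yU'_\gamma y^*)=\|\cL'^{\,\ell}y\|_2^2\geq0.97^{2\ell}\,0.9^\ell\,\tau(u_e)\geq(4/5)^\ell\tau(u_e).
\end{equation}

\emph{Step 2: the terms with much cancellation.} We have $\cI=\sum_{g\in B_k}\sum_{\sigma,\sigma'}\cI(g,\sigma,\sigma')$, where
$$\cI(g,\sigma,\sigma')=\E\,\tau\Big(u_w^*\;U_\omega^{X(g,\sigma)}\;U'_\gamma(g)g\;\big(U_{\omega'}^{X(g^{-1},\sigma')}\big)^*\Big).$$
Call $(g,\sigma,\sigma')$ bad if $\sigma+\sigma'\geq|g|-\delta$, and good otherwise.

For $X\subset\Gamma$, put $y_X=\E(u_\omega^*U_\omega^X)$ and $\mu(X)=\E\|U_\omega^X\|_2^2$. Then $\mu$ is a measure on $\Gamma$ of total mass at most $1$, and $\|y_X\|_2^2\leq\mu(X)$. Let $e_{ij}$ be the matrix units of $M_m$, and put $z_{gij}=\E\big(\overline{U'_\gamma(g)_{ij}}\,u_\gamma\big)$. Then
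$$\cI(g,\sigma,\sigma')=\sum_{i,j}\tau\big(z_{gij}^*\;y_{X(g,\sigma)}\,e_{ij}g\;y_{X(g^{-1},\sigma')}^*\big),$$
and hence
\begin{equation}\label{term}
|\cI(g,\sigma,\sigma')|\leq\sum_{i,j}\|z_{gij}\|\,\mu(X(g,\sigma))^{1/2}\,\mu(X(g^{-1},\sigma'))^{1/2}.
\end{equation}

Write $z_{gij}=\sum_hf_{gij}(h)u_h$, by collecting the sequences $\gamma$ which represent $h$. Since $\sum_g|U'_\gamma(g)_{ij}|^2\leq1$, Minkowski's inequality gives $\sum_g|f_{gij}(h)|^2\leq\nu^{*2\ell}(h)^2$. The function $f_{gij}$ is supported in the ball of radius $2\ell$ in $\F_2$. So by \eqref{isom}, Haagerup's inequality and (P3),
$$\sum_g\|z_{gij}\|^2\leq(2\ell+1)^3\,|\nu^{*2\ell}|_2^2\leq(2\ell+1)^3(3/4)^{2\ell}.$$
On the other hand, if $\sigma+\sigma'\geq l-\delta$, then Lemma \ref{cancel} (2) gives
$$\sum_{g\in W_l}\mu(X(g,\sigma))\,\mu(X(g^{-1},\sigma'))\leq|B_{14\delta+2}|.$$
There are at most $(2k+1)^3$ triples $(l,\sigma,\sigma')$. By \eqref{term} and the Cauchy--Schwarz inequality, the bad terms contribute at most
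$$(2k+1)^3m^2(2\ell+1)^{3/2}|B_{14\delta+2}|^{1/2}(3/4)^\ell$$
in absolute value. Comparing with \eqref{total}, we see that for large $\ell$ the sum of the good terms has absolute value at least $\frac12(4/5)^\ell\tau(u_e)$.

\emph{Step 3: selection of one term.} Expand each good term into matrix entries, and then according to word length. This writes the complex conjugate of their sum as $1/m$ times a sum of expectations of random variables
$$Z=\langle\hat T,a*b\rangle,\qquad T=(u_w)_{\beta\beta'}.$$
Here, for a good triple $(g,\sigma,\sigma')$, lengths $r,r'\leq R$ and indices $\beta,\beta',\beta_1,\beta_2$,
\begin{itemize}
\item $a$ is the restriction of $(U_\omega)_{\beta\beta_1}$ to $Y=X(g,\sigma)\cap W_{r'}$;
\item $b$ is the restriction of $U'_\gamma(g)_{\beta_1\beta_2}\;\delta_g*\big((U_{\omega'})_{\beta'\beta_2}\big)^*$ to $X=gX(g^{-1},\sigma')^{-1}\cap W_r$.
\end{itemize}
The number of these variables is at most $|B_1|^{2D_1\ell}$ times a polynomial in $\ell$. So for large $\ell$, one of them satisfies $|\E Z|\geq C_0^{-\ell}$. We fix it. Note that $|Z|\leq\|T\|\,|a|_2|b|_2\leq1$. The sets $X$ and $Y$ are not random, and by Lemma \ref{cancel} (1) the Gromov product $(s^{-1}|x)$ is at most $k$ for all $s\in Y$ and $x\in X$.

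\emph{Step 4: sampling.} Take $n$ independent copies $(\omega_i,\gamma_i,\omega'_i)$ of $(\omega,\gamma,\omega')$, with the associated $w_i,T_i,a_i,b_i,Z_i$. Put $t=K\ell$, so that $L=20t$. Consider the following conditions.
\begin{enumerate}
\item[(i)] Each $w_i$ has length greater than $2t$, and the $2n$ words $w_i^{\pm1}$ have distinct initial segments of length $t$.
\item[(ii)] $\sum_{i\neq j}|\tau(U_{\omega_j}^*U_{\omega_i})|^2\leq1$, and the same holds for the $\omega'_i$.
\end{enumerate}

The law of $w$ is $\nu^{*(2L+2\ell)}$. By (P3), it gives each point mass at most $(3/4)^{20t}\leq27^{-t}$. The ball of radius $2t$ in $\F_2$ has fewer than $2\cdot9^t$ elements, so $|w|\leq2t$ has probability at most $2\cdot3^{-t}$. Given its length, $w$ is uniformly distributed on a sphere. Hence for any two of the $2n$ words, including a pair $w_i,w_i^{-1}$, the probability that both are longer than $2t$ and that they share their first $t$ letters is at most $3^{-t}$. So (i) fails with probability at most $4n^23^{-t}$.

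Next put $H=\frac14\sum_{s\in S}U_s\otimes\overline{U_s}$. By \eqref{isom} and (P3), $\|H\|\leq\sqrt3/2+0.02<0.9$. Therefore for $i\neq j$,
$$\E|\tau(U_{\omega_j}^*U_{\omega_i})|^2=(\tau\otimes\bar\tau)\big((H^L)^*H^L\big)\leq0.81^{20t}\leq3^{-t}.$$
By Markov's inequality, (ii) fails with probability at most $2n^23^{-t}$.

Altogether, the probability of failure is at most $6n^23^{-t}\leq6\cdot2^{-K\ell}$. As $2^K>C_0$, this is less than $\frac12C_0^{-\ell}$ for large $\ell$. The average $\frac1n\sum_iZ_i$ is bounded by $1$, and its expectation is $\E Z$. Hence there is an outcome for which (i) and (ii) hold and
$$\Big|\sum_iZ_i\Big|\geq\frac12C_0^{-\ell}n.$$

By (i), fewer than $t$ letters cancel at each end of each factor in a reduced product of the $w_i^{\pm1}$. So the $w_i$ are free. By (ii), the Gram matrices of $(U_{\omega_i})$ and $(U_{\omega'_i})$ in $L^2$ have norm at most $2$. Since $|U'_{\gamma_i}(g)_{\beta_1\beta_2}|\leq1$, it follows that $(a_i/\sqrt{2m})$ and $(b_i/\sqrt{2m})$ are Bessel families. They form a $(k,R)$-family, and $C_0^{-\ell}/(4m)\geq C_1^{-\ell}$ for large $\ell$.
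\end{proof}

We can now bound $\Theta$ from below on any regular copy of $\F_2$. By Lemma \ref{upper}, the exponent $1-1/p$ cannot be improved when $\Gamma$ contains $\F_2$.

\begin{theorem}\label{growth}
Let $\Gamma$ be a subgroup of a hyperbolic group, let $2\leq p\leq\infty$, and let $u$ be a regular copy of $\F_2$ in $M_m(\Cp(\Gamma))$. For every $\eta>0$, there are arbitrarily large $n$ and free elements $w_1,\dots,w_n\in\F_2$ such that
$$\Theta(u_{w_1},\dots,u_{w_n})\geq n^{1-\frac1p-\eta}.$$
\end{theorem}

\begin{proof}
The $*$-homomorphism induced by an inclusion of groups preserves $\tau$ and does not increase $\Theta$. So we may assume that $\Gamma$ is hyperbolic.

Apply Lemma \ref{family} to the image of $u$ in $M_m(C^*_\lambda(\Gamma))$, which has the same Fourier coefficients as $u$. Then apply Lemma \ref{lower} to the entries $(u_{w_i})_{\beta\beta'}\in\Cp(\Gamma)$. Passing to an entry does not increase $\Theta$. Hence for $2^K>C_1$ and large $\ell$,
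$$\Theta(u_{w_1},\dots,u_{w_n})\geq\frac{C_1^{-\ell}}{C^{C_1\ell+1}(D\ell)^C}\,n^{1-\frac1p}\geq C_2^{-\ell}\,n^{1-\frac1p},$$
where $n=\lfloor(6/5)^{K\ell}\rfloor$ and $C_2=2C_1C^{C_1}$. The constant $C_2$ does not depend on $K$. Choose $K$ so large that also $(6/5)^{K\eta}>C_2$. Then $C_2^\ell\leq n^\eta$ for large $\ell$.
\end{proof}

Comparing the two bounds gives the main result.

\begin{theorem}\label{main}
Let $\Gamma$ be a subgroup of a hyperbolic group, and assume that $\Gamma$ contains $\F_2$. Let $2\leq d<\infty$ and $2\leq p,q\leq\infty$. The following are equivalent.
\begin{enumerate}
\item $q\geq p$.
\item There is a unital $*$-homomorphism $\Cq(\F_d)\to\Cp(\Gamma)$.
\item There is a $*$-homomorphism $\Cq(\F_d)\to\Cp(\Gamma)\otimes\K$ whose composition with the quotient map onto $C^*_\lambda(\Gamma)\otimes\K$ is non-zero.
\end{enumerate}
\end{theorem}

\begin{proof}
(1)$\Rightarrow$(2): Compose the canonical quotient map onto $\Cp(\F_d)$ with the map induced by $\F_d\subset\F_2\subset\Gamma$.

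(2)$\Rightarrow$(3): Tensor with a rank one projection.

(3)$\Rightarrow$(1): We may assume that $q<\infty$. Composing with the unital map $\Cq(\F_2)\to\Cq(\F_d)$, we may also assume that $d=2$. Let $\rho$ be the given homomorphism. The projection $\rho(1)$ is unitarily equivalent to a projection in some $M_m(\Cp(\Gamma))$. So we may suppose that $\rho$ takes its values there.

The image of $\rho(1)$ in $M_m(C^*_\lambda(\Gamma))$ is non-zero, and hence $\tau(\rho(1))>0$. By (P2), $\tau\circ\rho$ is a positive multiple of the canonical trace. Thus $u_h=\rho(h)$ is a regular copy of $\F_2$. Let $\eta>0$. By Theorem \ref{growth} and Lemma \ref{upper}, there are arbitrarily large $n$ with
$$n^{1-\frac1p-\eta}\leq\Theta(u_{w_1},\dots,u_{w_n})\leq\Theta(w_1,\dots,w_n)\leq2n^{1-\frac1q}.$$
Therefore $1/q\leq1/p+\eta$. Since $\eta$ is arbitrary, $q\geq p$.
\end{proof}

The first corollary contains \cite[Corollary 3.7]{ok}, which treats the canonical maps for $\Gamma=\Lambda=\F_d$.

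\begin{corollary}\label{morita}
Let $\Gamma$ and $\Lambda$ be subgroups of hyperbolic groups, both containing $\F_2$, and let $2\leq p,q\leq\infty$. If $\Cp(\Gamma)$ and $\Cq(\Lambda)$ are isomorphic, or only Morita equivalent, then $p=q$.
\end{corollary}

\begin{proof}
Morita equivalent unital $C^*$-algebras are stably isomorphic \cite{bgr}. So there is a $*$-homomorphism
$$\Cq(\F_2)\to\Cq(\Lambda)\otimes e_{11}\subset\Cq(\Lambda)\otimes\K\cong\Cp(\Gamma)\otimes\K$$
which sends $1$ to a full projection. A full projection survives in every non-zero quotient. Hence $q\geq p$ by Theorem \ref{main}, and $p\geq q$ by symmetry.
\end{proof}

\begin{corollary}\label{class}
Let $2\leq d,d'<\infty$ and $2\leq p,q\leq\infty$. Then $\Cp(\F_d)$ and $\Cq(\F_{d'})$ are isomorphic, or Morita equivalent, if and only if $p=q$ and $d=d'$.
\end{corollary}

\begin{proof}
The exponent is determined by Corollary \ref{morita}, and the rank by (P5).
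\end{proof}

When the target group is free, the condition on the reduced quotient in Theorem \ref{main} (3) can be dropped.

\begin{corollary}
Let $2\leq d,d'<\infty$ and $2\leq q<p\leq\infty$. Every $*$-homomorphism from $\Cq(\F_{d'})$ to $\Cp(\F_d)\otimes\K$ is zero. In particular, $\Cp(\F_d)$ contains no copy of $C^*_\lambda(\F_2)$ for $p>2$.
\end{corollary}

\begin{proof}
By Theorem \ref{main}, it is enough to show that a projection $T\in M_m(\Cp(\F_d))$ with zero image in $M_m(C^*_\lambda(\F_d))$ is zero. For each free generator $s$, write $\lambda(s)=\exp(iH_s)$ with $H_s$ bounded and self-adjoint. For $t\in[0,1]$, define a representation of $\F_d$ by $\pi_t(s)=\exp(itH_s)$.

Let $\pi$ be a faithful $\ell_p$-representation of $\Cp(\F_d)$. Each $\pi\otimes\pi_t$ is an $\ell_p$-representation. The function $t\mapsto\|(\pi\otimes\pi_t)(T)\|$ is continuous, as one sees by approximating $T$ from $M_m(\C\F_d)$. Its values lie in $\{0,1\}$, so it is constant. It equals $\|T\|$ at $t=0$, and it vanishes at $t=1$ by Fell's absorption principle.
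\end{proof}

\begin{remark}
The canonical maps are non-injective for every group containing $\F_2$ \cite{wi}. We have not been able to prove Corollary \ref{morita} in that generality. Hyperbolicity enters through (P4) and Lemmas \ref{half} and \ref{cancel}. Nor do we extend the characterization of positive definite functions in \cite[Theorem 3.4]{ok} to hyperbolic groups without the Haagerup property. The argument above avoids the need for it.
\end{remark}

\end{document}
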